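\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\vv}{\mathbf v}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
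\title{Switching deformations and the Weyl law for the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Gromov introduced the widths $\omega_p^m(M)$ of families of mod $2$ $m$-cycles in
a compact Riemannian $n$-manifold as a nonlinear analogue of the spectrum of the
Laplacian, and conjectured that they obey a Weyl law. This was known for $m=n-1$
and for $m=1$. We prove the conjecture for all $1\le m\le n-1$. We also prove a
parametric isoperimetric inequality proposed by Guth and Liokumovich, for
families that are continuous in mass. Both results are reduced to a deformation
theorem for families of chains, with constants independent of the number of
parameters. Its proof chooses local deformations separately at the vertices of a
triangulation of the parameter space and counts the switches between them.
\end{abstract}
\maketitle

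\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected Riemannian manifold of dimension $n$, possibly
with smooth boundary, and let $1\le m\le n-1$. The space $\ZZ_m(M,\partial M)$
of relative $m$-cycles with coefficients in $\Z_2$ carries a cohomology class
$\lambda$ of degree $n-m$, which detects the families of cycles that sweep out
$M$. A family $Z\colon X\to\ZZ_m(M,\partial M)$ is a \emph{$p$-sweepout} if
$Z^*\lambda^p\ne0$. With $\M$ the mass, the \emph{$p$-width} is
\[
 \omega_p^m(M)=\inf_Z\sup_{x\in X}\M(Z_x),
\]
where $Z$ ranges over the $p$-sweepouts without concentration of mass
(Section~\ref{sec:prelim}). The sequence of these numbers is the \emph{volume
spectrum} of $M$ in dimension $m$.

Gromov proposed the volume spectrum as an analogue of the spectrum of the
Laplacian \cite{Gromov88}. By his work and that of Guth \cite{Gromov03,Guth},
$\omega_p^m(M)$ lies between two positive multiples of $p^{1-m/n}$. Gromov
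conjectured that the ratio converges, and that the limit depends on $M$ only
through its volume \cite[Section~8]{Gromov03}. This statement is called the
\emph{Weyl law} for the volume spectrum.

Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law for $m=n-1$. Their
theorem led to the density and the equidistribution of minimal hypersurfaces for
generic metrics \cite{IMN,MNS}. For general $m$ they proved the law for Euclidean
domains, which defines the constant $a(n,m)>0$ in it. Their method also gives the
asymptotic lower bound on every manifold. Chodosh and Mantoulidis \cite{CM} showed
that $a(2,1)=\sqrt\pi$.

For the upper bound one has to assemble a sweepout of $M$ from almost Euclidean
pieces. The cycles in the pieces have boundaries on the walls between them, and
these boundaries must be filled continuously in the parameter. If $m=n-1$, a
mod $2$ filling inside the walls has mass at most the area of the walls. In
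higher codimension no such bound holds. Guth and Liokumovich \cite{GL} showed
that the Weyl law would follow from parametric versions of the isoperimetric
inequality and of the coarea inequality. In this way they settled the case
$(n,m)=(3,1)$. Staffa \cite{Staffa} then settled the case $m=1$ for all $n$. To
our knowledge, no case with $2\le m\le n-2$ was known on general manifolds.

The main result of this paper is the conjecture in all dimensions and
codimensions.

\begin{theoremA}
Let $M$ be a compact connected Riemannian $n$-manifold, possibly with smooth
boundary, and let $1\le m\le n-1$. Then
\[
 \lim_{p\to\infty}p^{-\frac{n-m}n}\,\omega_p^m(M)=a(n,m)\Vol(M)^{\frac mn}.
\]
\end{theoremA}

The same method bounds the mass of families of chains with given boundaries. Let
$\II_m(M)$ be the group of rectifiable mod $2$ $m$-chains with rectifiable
boundary. A \emph{family} is a map from a finite simplicial complex $X$ that is
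continuous in the flat norm. It has \emph{at most $D$ parameters} if
$\dim X\le D$; we always take $D\ge1$.

\begin{theoremB}
Let $M$ be closed and $1\le m\le n-1$. Let $H\colon X\to\II_m(M)$ be a family
with at most $D$ parameters, such that $H$ and $\partial H$ are continuous in
mass. Then $H$ is homotopic, with $\partial H$ fixed, to a family $H'$ without
concentration of mass that satisfies
\[
 \M(H'_x)\le C\Bigl(D^{-\frac1n}\,\M(\partial H_x)+D^{\frac{n-m}n}\Bigr)
 \qquad(x\in X),
\]
where $C$ depends only on $M$.
\end{theoremB}

For families of cycles only the second term remains. Its exponent is optimal, by
the lower bound for the widths. Applied to cones, Theorem~B gives the parametric
isoperimetric inequality proposed in \cite{GL}, for families in a cube that are
continuous in mass.

\begin{corollaryC}
Let $2\le m\le n-1$, and let $F$ be a family of mod $2$ $(m-1)$-cycles in
$[0,1]^n$ with at most $D$ parameters that is continuous in mass. Then there is a
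family $H$ of $m$-chains in $[0,1]^n$ with $\partial H_x=F_x$ and
\[
 \M(H_x)\le C(n)\Bigl(D^{-\frac1n}\,\M(F_x)+D^{\frac{n-m}n}\Bigr)\qquad(x\in X).
\]
\end{corollaryC}

Theorems~A and~B are deduced from one deformation theorem. A \emph{majorant} of a
family $Z\colon X\to\II_m(M)$ is a weakly continuous family of rectifiable
$m$-varifolds $V_x$, with real multiplicities, such that $\|Z_x\|\le\|V_x\|$.
Every family that is continuous in mass has one (Lemma~\ref{lem:major}). The
theorem removes almost all the mass that lies on a given set $W$, at a cost
determined by the dimension of $W$ and the number of parameters.

\begin{theoremD}
Let $M$ be closed, $1\le m\le n-1$ and $m\le s\le n$. Let $W\subset M$ be a
nonempty compact set whose $r$-separated subsets have at most $Ar^{-s}$ points
for $0<r\le1$. For every $\eps>0$ there is $C=C(M,A,s,\eps)$ such that the
following holds. Let $Z\colon X\to\II_m(M)$ be a family with at most $D$
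parameters and with a majorant $V$. Then there are smooth maps
$\phi_x\colon[0,1]\times M\to M$, depending continuously on $x$ in the $C^1$
topology, such that $\phi_{x,t}=\phi_x(t,\cdot)$ satisfies:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\phi_{x,0}=\id$, $|d\phi_{x,t}|\le C$ and
$|\partial_t\phi_{x,t}|\le CD^{-1/s}$;
\item the family $(\phi_{x,1})_\#Z_x$ has a majorant $V'$ with
\[
 \M(V'_x)\le\|V_x\|(M\setminus W)+\eps\,\M(V_x)+CD^{1-\frac ms}\qquad(x\in X).
\]
\end{enumerate}
\end{theoremD}

Parts of the proofs resemble Qin's work on the rigidity of Perelman's width
\cite{Qin}. There almost optimal families are transported between a manifold and
a model space by a comparison map, which is modified so as to be defined
everywhere \cite[Section~6]{Qin}. Fillings cannot be chosen continuously, so they
are chosen separately at the vertices of a fine triangulation of the parameter
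space. The switches between them are then studied through the sets of odd
multiplicity \cite[Section~4]{Qin}. In that paper one switch is singled out because it carries the
degree. Here the switches are an error term, and we have to show that few of them
occur at the same time.

To prove Theorem~A we transport an almost optimal sweepout from a Euclidean
domain to $M$ (Proposition~\ref{prop:transfer}). The result has almost the right
mass outside the walls of a triangulation. On the walls its mass is too large,
but only by a factor independent of $p$. Theorem~D with $s=n-1$ removes this
excess at a cost of order $p^{1-m/(n-1)}$, which is negligible. The boundaries of
the pieces are never estimated, so no parametric coarea inequality is needed.

To prove Theorem~D we cover $W$ by balls that each carry a fraction much smaller
than $1/D$ of the mass. Their radii depend on the parameter. In each ball one of
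finitely many maps collapses almost all the mass onto the $m$-skeleton of a grid,
where it has multiplicity at most one mod $2$. The right map depends on the
parameter as well. We switch between the maps in such a way that at most $D$ balls
are in transition at any parameter, and these carry little mass.

The collapses are a smooth form of the deformation of Federer and Fleming
\cite{FF}. Combining it with cancellation mod $2$ is the bend-and-cancel argument
of Guth \cite{Guth}. Changing a family in small balls, one after another, goes
back to Almgren and Pitts and underlies the localized families of \cite{GL}.
Scales adapted to a measure were used for eigenvalue bounds by Korevaar
\cite{Korevaar} and by Grigor'yan, Netrusov and Yau \cite{GNY}.

Section~\ref{sec:prelim} recalls the widths and the results of \cite{LMN} that we
need. Section~\ref{sec:switch} constructs the collapses and the switches, and
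Section~\ref{sec:deform} proves Theorem~D. Theorem~A is proved in
Section~\ref{sec:weyl}, and Theorem~B and Corollary~C in Section~\ref{sec:fill}.

\section{Preliminaries}\label{sec:prelim}

This section recalls mod $2$ chains and the widths, and records three properties
of families. Throughout, $1\le m\le n-1$ and $k=n-m$, and we write $\omega_p$ for
$\omega_p^m$. Balls $B=B(z,r)$ are open, and $tB=B(z,tr)$. A ball is understood to
come with its center and its radius $r_B$.

For mod $2$ chains we refer to \cite{Fleming} and \cite[4.2.26]{Federer}. A
rectifiable mod $2$ $j$-chain $T$ is given by a $j$-rectifiable Borel set of
finite measure, up to null sets, and addition is the symmetric difference. We put
$\|T\|=\HH^j\llcorner T$ and $\M(T)=\HH^j(T)$. For a Lipschitz map $f$, the chain
$f_\#T$ is the set of points with an odd number of preimages in $T$, up to a null
set; see also \cite[Section~2]{White}. On $\II_j(M)$ the flat norm is
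\[
 \FF(T)=\inf\{\M(T+\partial R)+\M(R):R\in\II_{j+1}(M)\}.
\]
The relative chains form the group
$\II_j(M,\partial M)=\II_j(M)/\II_j(\partial M)$, with the quotient flat norm and
the mass $\M(T)=\|T\|(M\setminus\partial M)$. The kernel of $\partial$ in it is
$\ZZ_j(M,\partial M)$. A family $Z$ is \emph{continuous in mass} if
$\M(Z_x+Z_{x'})\to0$ as $x'\to x$. It has \emph{no concentration of mass} if
\[
 \lim_{r\to0}\ \sup_{x\in X,\,y\in M}\|Z_x\|\bigl(B(y,r)\setminus\partial M\bigr)=0 .
\]

The class $\lambda$ is defined by Almgren's gluing construction
\cite{Almgren,Guth,LMN}. Let $Z\colon X\to\ZZ_m(M,\partial M)$ be a family and
$\delta>0$. On every sufficiently fine subdivision of $X$ there is a chain map
$\mathcal A$ from the mod $2$ simplicial chains to $\II_*(M,\partial M)$ that
raises dimensions by $m$, takes each vertex $v$ to $Z_v$, and takes every other
simplex to a chain of mass less than $\delta$. For a simplicial $k$-cycle $\zeta$,
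the relative $n$-cycle $\mathcal A(\zeta)$ is $0$ or the fundamental cycle $[M]$.
If $\delta$ is small and the subdivision is fine, the outcome depends only on the
homology class of $\zeta$ and the homotopy class of $Z$. The class
$Z^*\lambda\in H^k(X;\Z_2)$ is characterized by
\begin{equation}\label{eq:lambda}
 \mathcal A(\zeta)=\langle Z^*\lambda,\zeta\rangle\,[M].
\end{equation}
Restriction to the $kp$-skeleton of $X$ is injective on $H^{kp}(X;\Z_2)$. So every
$p$-sweepout restricts to a $p$-sweepout with at most $kp$ parameters.

We use the following results from \cite[Sections~2 and~3]{LMN}, which hold for all
$m$. Part (b) is the Lusternik--Schnirelmann inequality, which goes back to
\cite{Gromov03,Guth}.

\begin{theorem}[Liokumovich, Marques and Neves]\label{thm:LMN}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $p$ and $\delta>0$ there is a $p$-sweepout of $M$ that is
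continuous in mass and whose cycles have mass at most $\omega_p(M)+\delta$.
\item If $\Omega_1,\dots,\Omega_l\subset M$ are disjoint compact connected domains
with smooth boundary and $p\ge p_1+\dots+p_l$, then
$\omega_p(M)\ge\sum_i\omega_{p_i}(\Omega_i)$.
\item There is $a(n,m)>0$ such that
$p^{-k/n}\omega_p(\Omega)\to a(n,m)\Vol(\Omega)^{m/n}$ for every compact smooth
domain $\Omega\subset\R^n$ diffeomorphic to a ball.
\end{enumerate}
\end{theorem}

For varifolds we refer to \cite{Simon}. A rectifiable $m$-varifold $V$ is given by
an $m$-rectifiable set $R$ and an integrable multiplicity $\theta\ge0$ on $R$. Its
weight is $\|V\|=\theta\,\HH^m\llcorner R$, and $\M(V)=\|V\|(M)$. We write
$\vv(R)$ if $\theta=1$. Weak convergence means convergence of the associated
measures on the bundle of tangent $m$-planes. For a $C^1$ map $f$ the varifold
$f_\#V$ is rectifiable. By the area formula, its multiplicity at almost every
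point is the sum of $\theta$ over the preimages, and
\begin{equation}\label{eq:push}
 \M(f_\#V)\le\int|df|^m\,d\|V\| ,
\end{equation}
where $|df|$ is the operator norm. On a compact manifold, $f_\#V$ depends
continuously on the pair $(f,V)$, for the $C^1$ topology and the weak topology.

The following lemma shows that majorants are a substitute for continuity in mass.

\begin{lemma}\label{lem:major}
Let $M'$ be a compact Riemannian manifold and $Z\colon X\to\II_m(M')$ a family of
absolute chains.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $Z$ is continuous in mass, then $\vv(Z_x)$ is a majorant of $Z$.
\item If $Z$ has a majorant, then $Z$ has no concentration of mass.
\item Let $M$ be closed, and let $f_x\colon M'\to M$ depend continuously on $x$ in
the $C^1$ topology. Then $(f_x)_\#Z_x$ is a family. If $V$ is a majorant of $Z$,
then $(f_x)_\#V_x$ is a majorant of it.
\end{enumerate}
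\end{lemma}
\begin{proof}
(a) Two rectifiable sets have the same tangent plane at almost every common
point. So $\vv(Z_x)-\vv(Z_{x'})$ has total variation $\M(Z_x+Z_{x'})$.

(b) Otherwise there are $x_i\to x$, $y_i\to y$ and $r_i\to0$ such that
$\|V_{x_i}\|(B(y_i,r_i))$ is bounded away from zero. Then $\|V_x\|$ has an atom at
$y$, which is impossible for a rectifiable varifold of dimension $m\ge1$.

(c) The maps $f_x$ are uniformly Lipschitz. By the homotopy formula, for $x'$ near
$x$,
\[
 \FF\bigl((f_{x'})_\#Z_{x'}+(f_x)_\#Z_x\bigr)\le C\,\FF(Z_{x'}+Z_x)
 +C\sup_{M'}d(f_{x'},f_x)\,\bigl(\M(Z_x)+\M(\partial Z_x)\bigr).
\]
This gives continuity. The varifold $(f_x)_\#V_x$ has multiplicity at least one
almost everywhere on $f_x(Z_x)$, and this set contains $(f_x)_\#Z_x$.
\end{proof}

\section{Collapses and switches}\label{sec:switch}

This section contains the two local ingredients of Theorem~D.
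Lemma~\ref{lem:collapse} provides finitely many maps of a ball, one of which
collapses most of any given measure onto an $m$-dimensional set.
Lemma~\ref{lem:switch} passes between such choices as the parameter varies.

In this section and the next $M$ is closed. We fix $r_0\in(0,1]$ such that, for
every $z\in M$, the map $\exp_z$ is a $2$-bi-Lipschitz diffeomorphism on the ball
of radius $4r_0$.

In the first lemma, $E_\psi$ is the part of the support of $\psi$ on which the
collapse fails. Part (b) says that this part can be made negligible even after
multiplication by the largest possible Jacobian.

\begin{lemma}[collapses]\label{lem:collapse}
For every $\eta>0$ there are $L\ge1$ and $C_\eta$ with the following property. Let
$B=B(z,r)$ with $r\le r_0$. There are a compact $m$-rectifiable set $S_B\subset M$
with $\HH^m(S_B)\le C_\eta r^m$, a finite set of smooth maps $\psi\colon M\to M$,
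and for each $\psi$ compact sets $E_\psi\subset K_\psi$ with
$B\subset K_\psi\subset2B$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the map $\psi$ is the identity outside $K_\psi$, the set
$K_\psi\setminus E_\psi$ is open, and $\psi(K_\psi\setminus E_\psi)\subset S_B$;
\item for every finite Borel measure $\mu$ on $M$, one of the maps satisfies
$L^m\mu(E_\psi)\le\eta\,\mu(2B)$;
\item every convex combination of the maps $\psi$ and the identity, formed in
normal coordinates at $z$, is a smooth map of $M$ that fixes the points outside
$2B$, maps $3B$ into itself, and has differential of norm at most $L$.
\end{enumerate}
\end{lemma}

We call these maps the \emph{collapses of $B$ with precision $\eta$}.

\begin{proof}
We work in normal coordinates, scaled so that $B$ is the unit ball of $\R^n$. Let
$q\ge n$ be an integer, to be chosen below, and $\delta=q^{-m-1}$.

For $a\in\{0,\dots,q-1\}$ let $I_a=\bigl[\frac{4a+1}{4q},\frac{4a+3}{4q}\bigr]+\Z$.
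These closed sets are disjoint. Choose a smooth nondecreasing function
$h_a\colon\R\to\R$ with $h_a(0)=0$, $h_a(t+1)=h_a(t)+1$ and $h_a'\le4q$ that takes
integer values outside $I_a$. Then $|h_a(t)-t|\le1$. For
$\mathbf a=(a_1,\dots,a_n)$ put
\[
 h_{\mathbf a}(y)=\bigl(\delta h_{a_1}(y_1/\delta),\dots,\delta h_{a_n}(y_n/\delta)\bigr).
\]
Let $\Gamma_{\mathbf a}$ be the closed set of those $y$ for which
$y_i/\delta\in I_{a_i}$ for at least $m+1$ indices $i$. If
$y\notin\Gamma_{\mathbf a}$, then at least $n-m$ coordinates of $h_{\mathbf a}(y)$
lie in $\delta\Z$. So $h_{\mathbf a}(y)$ lies in the $m$-skeleton of the cubical
grid with vertices $\delta\Z^n$. Let $S_B$ be the part of this skeleton in
$\{|y|\le3\}$.

For $b\in\{0,\dots,\delta^{-1}-1\}$ let $\rho_b=1+(b+\frac14)\delta$ and
$\rho'_b=1+(b+\frac34)\delta$. Choose a smooth function $\chi_b$ with values in
$[0,1]$ and $|\nabla\chi_b|\le4/\delta$ that equals $1$ for $|y|\le\rho_b$ and $0$
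for $|y|\ge\rho_b'$. The maps and sets of the lemma are indexed by the pairs
$(\mathbf a,b)$:
\begin{gather*}
 \psi(y)=y+\chi_b(y)\bigl(h_{\mathbf a}(y)-y\bigr),\qquad K_\psi=\{|y|\le\rho'_b\},\\
 E_\psi=\{\rho_b\le|y|\le\rho'_b\}\cup(\Gamma_{\mathbf a}\cap K_\psi).
\end{gather*}
We have $|h_{\mathbf a}(y)-y|\le\sqrt n\,\delta\le1$ and
$K_\psi\setminus E_\psi=\{|y|<\rho_b\}\setminus\Gamma_{\mathbf a}$, which gives (a).
In the coordinates, $|d\psi|\le4q+4\sqrt n\le8nq$. So (c) holds on $M$ with
$L=32nq$.

Now choose $(\mathbf a,b)$ uniformly at random, and fix $y$. The events
$y_i/\delta\in I_{a_i}$ are independent, and each has probability at most $1/q$.
Hence $y\in\Gamma_{\mathbf a}$ with probability at most $2^nq^{-m-1}$. The shells
$\{\rho_b\le|y|\le\rho_b'\}$ are disjoint, so $y$ lies in the chosen one with
probability at most $\delta$. The mean of $L^m\mu(E_\psi)$ is therefore at most
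\[
 (32nq)^m(2^n+1)\,q^{-m-1}\mu(2B).
\]
For $q$ large in terms of $n$ and $\eta$ this gives (b). Undoing the scaling, we
get $\HH^m(S_B)\le C_\eta r^m$.
\end{proof}

In the second lemma one should think of $i$ as a ball, of $O_i$ as the set of maps
available for it, and of $U_{i,o}$ as the set of parameters at which the map $o$
is acceptable. The number of switches is bounded by the number of parameters,
however many balls there are. The formula in the proof is a variant of the
Alexander--Whitney approximation of the diagonal.

\begin{lemma}[switches]\label{lem:switch}
Let $X$ be a finite simplicial complex with $\dim X\le D$. For $i=1,\dots,\nu$ let
$(U_{i,o})_{o\in O_i}$ be a finite open cover of $X$. There are continuous
functions $w_{i,o}\colon X\to[0,1]$ with $\sum_ow_{i,o}=1$ and $w_{i,o}=0$ outside
$U_{i,o}$, and for each $x\in X$ a set $\Sigma(x)$ of at most $D$ indices, such
that:
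\begin{enumerate}[label=\textup{(\alph*)}]
\item if $i\notin\Sigma(x)$, then one of the functions $w_{i,o}$ equals $1$ on a
neighborhood of $x$;
\item if $i\in\Sigma(x)$, then $x\in U_{i,o}$ for at least two elements $o\in O_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Subdivide $X$ so finely that, for each vertex $v$ and each $i$, the open star of
$v$ lies in some $U_{i,o}$. Choose such an element $o=o_i(v)$. Order the vertices,
and let $\beta_v(x)$ be the barycentric coordinates of $x$. They divide $[0,1]$
into the consecutive intervals
\[
 J_v(x)=\Bigl[\sum_{v'<v}\beta_{v'}(x),\ \sum_{v'\le v}\beta_{v'}(x)\Bigr].
\]
With $|\cdot|$ the length, put
\[
 u_{i,o}(x)=\nu\sum_{v\,:\,o_i(v)=o}\Bigl|J_v(x)\cap\Bigl[\frac{i-1}\nu,\frac i\nu\Bigr]\Bigr|.
\]
These functions are continuous, and $\sum_ou_{i,o}=1$. If $u_{i,o}(x)>0$, then $x$
lies in the open star of a vertex $v$ with $o_i(v)=o$, hence in $U_{i,o}$.

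Let $\Sigma(x)$ be the set of $i$ for which at least two of the numbers
$u_{i,o}(x)$ are positive. Then (b) holds. At most $D+1$ of the intervals $J_v(x)$
have positive length, so they have at most $D$ end points in $(0,1)$. For
$i\in\Sigma(x)$ one of these end points lies in $(\frac{i-1}\nu,\frac i\nu)$. Hence
$\Sigma(x)$ has at most $D$ elements.

Finally, let $\tilde u_{i,o}=\max\{u_{i,o}-\frac1{2\#O_i},0\}$ and
$w_{i,o}=\tilde u_{i,o}/\sum_{o'}\tilde u_{i,o'}$. The denominator is positive,
since $\max_ou_{i,o}\ge1/\#O_i$. If $u_{i,o}(x)=1$, then $\tilde u_{i,o'}=0$ near
$x$ for all $o'\ne o$. This gives (a).
\end{proof}

\section{The deformation theorem}\label{sec:deform}

We now turn to Theorem~D, with $W$, $A$ and $s$ as in its statement. A ball in
transition may expand all the mass that it contains, so each ball in use must
contain little mass. Where the mass is concentrated, this forces us to use smaller
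balls. Lemma~\ref{lem:balls} selects them from a fixed finite collection. They
overlap, and we apply their collapses in a bounded number of rounds.

The rounds are indexed by the colors in the lemma below. The conditions on a ball
leave some room, so that it can be switched on and off continuously.

\begin{lemma}\label{lem:balls}
There are an integer $\kappa=\kappa(M)$ and a constant $C=C(M,A,s)$ with the
following property. Let $(\mu_x)_{x\in X}$ be a weakly continuous family of
nonzero finite measures on $M$ without atoms, let $N\ge1$, and put
$\ell=r_0N^{-1/s}$. Then there is a finite collection $\BB$ of balls of radius at
most $\ell$, each with a color in $\{1,\dots,\kappa\}$, a closed set
$X_B^-\subset X$ and an open set $X_B^+\supset X_B^-$. Call $B$ \emph{required at
$x$} if $x\in X_B^-$, and \emph{allowed at $x$} if $x\in X_B^+$. For every $x$:
\begin{enumerate}[label=\textup{(\alph*)}]
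\item the required balls cover $W$;
\item if $B\ne B'$ are allowed and have the same color, then $3B\cap3B'=\emptyset$;
\item every allowed ball has $\mu_x(3B)\le2\mu_x(M)/N$;
\item the sum of $r_B^m$ over the allowed balls is at most $CN^{1-m/s}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tau_x=\mu_x(M)/N$ and
\[
 \varrho_x(y)=\max\bigl\{r\in(0,\ell]:\mu_x(B(y,r))\le(2-r/\ell)\,\tau_x\bigr\}.
\]
The set on the right is nonempty, as $\mu_x$ has no atoms. It is an interval with a
largest element, as $\mu_x(B(y,r))$ is nondecreasing and left continuous in $r$.
The inclusion $B(y',r-d(y,y'))\subset B(y,r)$ shows that $\varrho_x$ is
$1$-Lipschitz. Moreover
\begin{align*}
 \mu_x\bigl(\overline{B(y,r)}\bigr)&<(2-r/\ell)\,\tau_x&&\text{if }0<r<\varrho_x(y),\\
 \mu_x\bigl(B(y,r)\bigr)&>(2-r/\ell)\,\tau_x\ge\tau_x&&\text{if }\varrho_x(y)<r\le\ell.
\end{align*}
The measure of a closed set is upper semicontinuous in $x$, and that of an open set
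is lower semicontinuous. So both strict inequalities persist for nearby $x$, and
$\varrho_x(y)$ is continuous in $x$. It follows that $\varrho$ is continuous on
$X\times M$ and has a positive minimum.

Let $r_j=2^{-j}\ell$, and choose $j_1$ with $20r_{j_1}\le\min\varrho$. For
$0\le j\le j_1$ choose a maximal $r_j$-separated subset of $W$. The balls of radius
$r_j$ about its points are the balls of \emph{level $j$}. They cover $W$. Let $\BB$
consist of the balls of all these levels. For $B=B(z,r)\in\BB$ put
\[
 X_B^-=\{x:16r\le\varrho_x(z)\le64r\},\qquad X_B^+=\{x:8r<\varrho_x(z)<128r\}.
\]
The metric of $M$ is doubling. So there is $\kappa_0=\kappa_0(M)$ such that the
balls of each level can be divided into $\kappa_0$ classes, with the balls $3B$
disjoint within each class. The color of a ball is the pair formed by its class and
its level modulo $6$. Thus $\kappa=6\kappa_0$.

(a) Let $y\in W$. As $\varrho_x(y)\le\ell$, there is $j\le j_1$ with
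$20r_j\le\varrho_x(y)<40r_j$. A ball $B(z,r_j)$ of level $j$ contains $y$, and
$19r_j\le\varrho_x(z)\le41r_j$. This ball is required.

(b) Let $B(z,r)$ and $B(z',r')$ be allowed, with $r'\le r$, and suppose that their
triples meet. Then $8r<\varrho_x(z)\le\varrho_x(z')+6r<128r'+6r$, so $r<64r'$. The
levels differ by at most $5$. If the colors agree, the levels and the classes
agree, and the balls are the same.

(c) This follows from $3r<\varrho_x(z)$.

(d) We show that each level has at most $CN$ allowed balls. If $128r_j>\ell$, then
level $j$ has at most $A(128/\ell)^s\le CN$ balls altogether. If $128r_j\le\ell$,
then every allowed ball of level $j$ has $\mu_x(128B)>\tau_x$. By the doubling
property, the balls $128B$ of one level cover each point at most $C$ times. So
there are at most $C\mu_x(M)/\tau_x=CN$ allowed ones. The sum in (d) is therefore
at most $CN\sum_jr_j^m\le2CN\ell^m$.
\end{proof}

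The three lemmas can now be put together.

\begin{proof}[Proof of Theorem~D]
We may assume $\eps\le1$. Adding a fixed rectifiable varifold of mass one to all
$V_x$ changes the right side in (b) by at most $2\le2D^{1-m/s}$. So we may also
assume that the measures $\mu_x=\|V_x\|$ are nonzero. It suffices to prove (b) with
$(\kappa+3)\eps$ in place of $\eps$, where $\kappa$ is given by
Lemma~\ref{lem:balls}. Below, $C$ denotes constants that depend only on
$M,A,s,\eps$.

\emph{Step 1.} We choose the constants. The collapses will be applied in the order
of their colors. An error made in one round can be enlarged by the later rounds, so
the earlier rounds must be more precise. For $c=\kappa,\kappa-1,\dots,1$ in turn,
let
\begin{equation}\label{eq:eta}
 \eta_c=\eps\,(L_{c+1}\cdots L_\kappa)^{-m},
\end{equation}
and let $L_c$ be the constant of Lemma~\ref{lem:collapse} for $\eta_c$. Put
$L=L_1\cdots L_\kappa$ and
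\begin{equation}\label{eq:N}
 N=2DL^m/\eps .
\end{equation}
Let $\BB$ be the collection of Lemma~\ref{lem:balls} for this $N$, and
$\nu=\#\BB$.

\emph{Step 2.} We define the maps. A \emph{state} of a ball $B\in\BB$ of color $c$
is the identity or a collapse of $B$ with precision $\eta_c$. The identity is
\emph{admissible at $x$} if $B$ is not required at $x$. A collapse $\psi$ is
\emph{admissible at $x$} if $B$ is allowed at $x$ and
\begin{equation}\label{eq:adm}
 L_c^m\,\mu_x(E_\psi)<\eta_c\bigl(\mu_x(2B)+\mu_x(M)/\nu\bigr).
\end{equation}
These conditions are open in $x$, since $E_\psi$ is closed and $2B$ is open. By
Lemma~\ref{lem:collapse}(b), every ball has an admissible state at every $x$. We
apply Lemma~\ref{lem:switch} to the resulting $\nu$ open covers of $X$. It gives
functions $w_{B,o}$, where $o$ runs through the states of $B$, and sets
$\Sigma(x)\subset\BB$. In normal coordinates at the center of $B$ put
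\[
 \psi_{B,x,t}=(1-t)\,\id+t\sum_ow_{B,o}(x)\,o\qquad(0\le t\le1).
\]
Let $\phi^c_{x,t}$ be the composition of these maps over the balls of color $c$, in
a fixed order, and let
\[
 \phi_{x,t}=\phi^\kappa_{x,t}\circ\dots\circ\phi^1_{x,t}.
\]
This is smooth on $[0,1]\times M$ and depends continuously on $x$ in $C^1$.

If $B$ is not allowed at $x$, then $\psi_{B,x,t}=\id$. By Lemmas~\ref{lem:balls}(b)
and~\ref{lem:collapse}(c), the map $\phi^c_{x,t}$ therefore equals $\psi_{B,x,t}$
on $3B$ for each allowed ball $B$ of color $c$, and it is the identity elsewhere.
Hence $|d\phi^c_{x,t}|\le L_c$ and $|\partial_t\phi^c_{x,t}|\le12\ell$. The chain
rule gives $|d\phi_{x,t}|\le L$ and
$|\partial_t\phi_{x,t}|\le12\kappa L\ell\le CD^{-1/s}$, which is (a). For the rest
of the proof we put $t=1$ and omit it from the notation. We also write
$\phi_x^{>c}=\phi^\kappa_x\circ\dots\circ\phi^{c+1}_x$.

\emph{Step 3.} We describe the maps near a fixed parameter $x_0$. There is an open
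neighborhood $U$ of $x_0$ on which every ball $B\notin\Sigma(x_0)$ has a constant
state $\psi_{B,x}$, and this state is admissible on $U$. Let $\BB_0$ be the set of
these balls for which the state is a collapse $\psi$. Define
\[
 (K_B,E_B)=\begin{cases}
 (K_\psi,E_\psi)&\text{if }B\in\BB_0,\\
 (\overline{2B},\overline{2B})&\text{if }B\in\Sigma(x_0),\\
 (\emptyset,\emptyset)&\text{otherwise.}
 \end{cases}
\]
For $x\in U$, the map $\psi_{B,x}$ is the identity outside the closed set $K_B$.
A ball in $\Sigma(x_0)$ has two admissible states at $x_0$, one of which is a
collapse. So all balls with $K_B\ne\emptyset$ are allowed at $x_0$, and the sets
$K_B$ of one color are disjoint. For a ball that is required at $x_0$ the identity
is not admissible, so $K_B\supset B$. By Lemma~\ref{lem:balls}(a), the closed set
$K=\bigcup_BK_B$ contains $W$.

For $y\in K$, the \emph{first ball} of $y$ is the ball $B$ of least color with
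$y\in K_B$. If its color is $c$ and $x\in U$, then $\phi_x^1,\dots,\phi_x^{c-1}$
are the identity near $y$. Let $G$ be the set of those $y\in K$ whose first ball
$B$ satisfies $y\notin E_B$. It is the union, over $B\in\BB_0$, of the open sets
$K_B\setminus E_B$ with the closed sets $K_{B'}$ of smaller color removed. So $G$
is open. The balls of $\BB_0$ are allowed on all of $U$. By
Lemma~\ref{lem:collapse}(a), with $c(B)$ the color of $B$,
\begin{equation}\label{eq:killed}
 \phi_x(G)\subset\bigcup_{B\in\BB_0}\phi_x^{>c(B)}(S_B)\qquad(x\in U).
\end{equation}

\emph{Step 4.} We estimate the mass outside $G$. Write $\mu=\mu_{x_0}$. On
$M\setminus K$ the map $\phi_{x_0}$ is the identity. A point of $K\setminus G$ lies
in $E_B$ for its first ball $B$, and there
$|d\phi_{x_0}|\le L_{c(B)}\cdots L_\kappa$. Hence
\[
 \int_{M\setminus G}|d\phi_{x_0}|^m\,d\mu\le\mu(M\setminus W)
 +\sum_{B\in\BB}(L_{c(B)}\cdots L_\kappa)^m\mu(E_B).
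\]
By \eqref{eq:eta} and \eqref{eq:adm}, the term of a ball $B\in\BB_0$ is at most
$\eps(\mu(2B)+\mu(M)/\nu)$. The balls $2B$ of one color in $\BB_0$ are disjoint, so
these terms add up to at most $(\kappa+1)\eps\mu(M)$. There are at most $D$ balls
in $\Sigma(x_0)$. By Lemma~\ref{lem:balls}(c) and \eqref{eq:N}, their terms add up
to at most
\[
 D\cdot L^m\cdot2\mu(M)/N=\eps\mu(M).
\]
The indicator function of the closed set $M\setminus G$ is a decreasing limit of
continuous functions. As $\mu(M)>0$, there is a continuous $\chi\colon M\to[0,1]$
with $\chi=1$ on $M\setminus G$ and
\begin{equation}\label{eq:outside}
 \int\chi\,|d\phi_{x_0}|^m\,d\mu<\mu(M\setminus W)+(\kappa+3)\eps\mu(M).
\end{equation}

\emph{Step 5.} We construct the majorant. For $x\in U$ put
\[
 V_x^U=(\phi_x)_\#(\chi V_x)+\sum_{B\in\BB_0}\bigl(\phi_x^{>c(B)}\bigr)_\#\vv(S_B).
\]
This is a rectifiable varifold that depends continuously on $x\in U$. The first
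term has multiplicity at least one almost everywhere on $\phi_x(Z_x\setminus G)$.
By \eqref{eq:killed}, the sum has multiplicity at least one almost everywhere on
$\phi_x(G)$. The chain $(\phi_x)_\#Z_x$ lies in the union of these two sets. Since
it is a mod $2$ chain, its multiplicity is at most one. Therefore
\begin{equation}\label{eq:dom}
 \|(\phi_x)_\#Z_x\|\le\|V_x^U\|\qquad(x\in U).
\end{equation}
By \eqref{eq:push} and Lemmas~\ref{lem:collapse} and~\ref{lem:balls}(d), the sum in
$V^U_{x_0}$ has mass at most $C\sum_{B\in\BB_0}r_B^m\le CD^{1-m/s}$. Together with
\eqref{eq:outside} this gives, for $x=x_0$,
\begin{equation}\label{eq:local}
 \M(V_x^U)<\mu_x(M\setminus W)+(\kappa+3)\eps\,\mu_x(M)+CD^{1-m/s}.
\end{equation}
The left side is continuous in $x$, and the right side is lower semicontinuous.
After shrinking $U$, the inequality holds on all of $U$. Cover $X$ by finitely many
such neighborhoods, take a subordinate partition of unity $(\xi_U)$, and put
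$V'_x=\sum_U\xi_U(x)V^U_x$. The inequalities \eqref{eq:dom} and \eqref{eq:local}
pass to convex combinations. The chains $(\phi_x)_\#Z_x$ form a family by
Lemma~\ref{lem:major}(c), and $V'$ is the majorant required in (b).
\end{proof}

\begin{remark}
The coefficient group enters in \eqref{eq:dom}. Arbitrarily many sheets of $Z_x$
may be mapped onto $S_B$, but only the points of odd multiplicity remain. The
number of parameters enters through the bound $\#\Sigma(x)\le D$. The number of
balls and the subdivision of $X$ depend on the family, but neither appears in the
estimates.
\end{remark}

\section{The Weyl law}\label{sec:weyl}

The goal of this section is Theorem~A. Proposition~\ref{prop:transfer} transports
relative cycles from a Euclidean domain to a closed manifold, and Theorem~D removes
the mass that this creates on the walls.

The domain consists of Euclidean copies of the simplices of a triangulation, joined
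by thin tubes as in \cite{LMN}. We map the whole domain onto each simplex
separately and add the images. A coloring of the vertices, as in Alexander's
construction of branched coverings \cite{Alexander}, makes the boundaries cancel in
pairs.

\begin{proposition}[transfer]\label{prop:transfer}
Let $M$ be closed and $\eps>0$. There are a compact smooth domain
$\Omega\subset\R^n$ diffeomorphic to a ball, a finite union $W\subset M$ of smooth
$(n-1)$-simplices, a constant $\Lambda\ge1$ and a chain map
$\Theta\colon\II_*(\Omega,\partial\Omega)\to\II_*(M)$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Vol(\Omega)\le(1+\eps)^{n+1}\Vol(M)$;
\item $\M(\Theta T)\le\Lambda\,\M(T)$ for every chain $T$, and
$\|\Theta T\|(M\setminus W)\le(1+\eps)^m\M(T)$ for every $m$-chain $T$;
\item if $Z$ is a $p$-sweepout of $\Omega$ that is continuous in mass, then
$\Theta Z$ is a $p$-sweepout of $M$ that is continuous in mass.
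\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1.} We choose the domain. Take a smooth triangulation of $M$ and
subdivide it barycentrically several times. Color each vertex of the last
subdivision by the dimension of the simplex of which it is the barycenter. Then
the vertices of each $n$-simplex $\sigma$ have the colors $0,\dots,n$. Fix an
$n$-simplex $\Delta\subset\R^n$ with vertices colored in the same way. Let
$\iota_\sigma\colon\Delta\to\sigma$ be the parametrization that preserves the
colors and is affine with respect to the triangulation. Let $W$ be the
$(n-1)$-skeleton.

On each simplex of the original triangulation the metric is a continuous field of
inner products. After sufficiently many subdivisions, each $\iota_\sigma$ therefore
distorts the lengths of tangent vectors by a factor at most $1+\eps$, in both
directions, for a suitable constant inner product on $\Delta$. So there are
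simplices $P_\sigma\subset\R^n$ and orientation-preserving affine isomorphisms
$\alpha_\sigma\colon P_\sigma\to\Delta$ such that
$\iota_\sigma\circ\alpha_\sigma$ is $(1+\eps)$-Lipschitz and
$\Vol(P_\sigma)\le(1+\eps)^n\Vol(\sigma)$. Translate the $P_\sigma$ so that they lie
far apart along a line. Enclose each in a slightly larger smooth convex body, and
join consecutive bodies by thin tubes. This gives a domain $\Omega$ that is
diffeomorphic to a ball, contains all $P_\sigma$ in its interior, and satisfies
(a).

\emph{Step 2.} We define $\Theta$. Fix a Lipschitz map
$\beta\colon\partial\Omega\to\partial\Delta$ of degree one. The set
$\Omega\setminus\operatorname{int}P_\sigma$ is a compact connected oriented
manifold. On its boundary consider the map to $\partial\Delta$ that equals $\beta$
on $\partial\Omega$ and $\alpha_\sigma$ on $\partial P_\sigma$. It has degree
$1-1=0$, so it extends over the manifold by Hopf's theorem. The extension can be
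taken Lipschitz, since the boundary values are Lipschitz and $\partial\Delta$ is a
Lipschitz neighborhood retract. We obtain a Lipschitz map
$b_\sigma\colon\Omega\to\Delta$ with
\[
 b_\sigma=\alpha_\sigma\ \text{on }P_\sigma,\qquad
 b_\sigma=\beta\ \text{on }\partial\Omega,\qquad
 b_\sigma(\Omega\setminus\operatorname{int}P_\sigma)\subset\partial\Delta .
\]
For a rectifiable chain $T$ in $\Omega$ put
\[
 \Theta T=\sum_\sigma(\iota_\sigma\circ b_\sigma)_\#T .
\]
On $\II_*(\Omega)$ this commutes with the boundary operator.

Suppose that $T$ lies in $\partial\Omega$. Then
$\Theta T=\sum_\sigma(\iota_\sigma)_\#\beta_\#T$. Write $\beta_\#T$ as a sum of
rectifiable chains, each contained in one facet of $\Delta$, and let $F$ be such a
facet. As $M$ is closed, every $\sigma$ shares its face $\iota_\sigma(F)$ with
exactly one other $n$-simplex $\sigma'$. Since the parametrizations preserve the
colors, $\iota_\sigma=\iota_{\sigma'}$ on $F$. The terms cancel in pairs, and
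$\Theta T=0$. Thus $\Theta$ is a chain map on $\II_*(\Omega,\partial\Omega)$, and
$\Theta T$ depends only on the part of $T$ in the interior of $\Omega$.

\emph{Step 3.} We verify (b) and (c). The first bound in (b) holds because $\Theta$
is a finite sum of Lipschitz push-forwards. The part of $\Theta T$ in the interior
of $\sigma$ is the image of the part of $T$ in the interior of $P_\sigma$ under
$\iota_\sigma\circ\alpha_\sigma$. As the $P_\sigma$ are disjoint, the second bound
follows. For $T=[\Omega]$ the same description gives $\Theta[\Omega]=[M]$.

By (b), the chain map $\Theta$ is continuous in mass and in the flat norm. Let
$\mathcal A$ be a chain map for $Z$ as in \eqref{eq:lambda}, on a fine subdivision
and with masses less than $\delta$. Then $\Theta\circ\mathcal A$ is such a chain
map for $\Theta Z$, with masses less than $\Lambda\delta$. Taking $\delta$ small
and using $\Theta[\Omega]=[M]$, we get $(\Theta Z)^*\lambda=Z^*\lambda$. This
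proves (c).
\end{proof}

The proposition and Theorem~D give the upper bound in Theorem~A. For completeness
we also include the lower bound, whose proof is that of \cite{LMN}.

\begin{proof}[Proof of Theorem~A]
Write $a=a(n,m)$, and let $\eps\in(0,1)$.

\emph{Step 1.} We prove the upper bound for closed $M$. Let $\Omega$, $W$,
$\Lambda$ and $\Theta$ be given by Proposition~\ref{prop:transfer}. They do not
depend on $p$. By Theorem~\ref{thm:LMN}(a), there is a $p$-sweepout $Z$ of $\Omega$
that is continuous in mass and has $\M(Z_x)\le\omega_p(\Omega)+1$. We may assume
that it has at most $kp$ parameters. The family $\Theta Z$ is a $p$-sweepout of $M$
with the majorant $V_x=\vv(\Theta Z_x)$, and
\[
 \|V_x\|(M\setminus W)\le(1+\eps)^m\bigl(\omega_p(\Omega)+1\bigr),\qquad
 \M(V_x)\le\Lambda\bigl(\omega_p(\Omega)+1\bigr).
\]
The set $W$ satisfies the hypothesis of Theorem~D with $s=n-1$. We apply that
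theorem to $\Theta Z$, with $D=kp$ and with $\eps/\Lambda$ in place of $\eps$. The
family $(\phi_{x,1})_\#\Theta Z_x$ is homotopic to $\Theta Z$, by
Lemma~\ref{lem:major}(c), so it is a $p$-sweepout. It has no concentration of mass,
by Lemma~\ref{lem:major}(b). Hence
\begin{equation}\label{eq:upper}
 \omega_p(M)\le\bigl((1+\eps)^m+\eps\bigr)\bigl(\omega_p(\Omega)+1\bigr)
 +C\,p^{1-\frac m{n-1}},
\end{equation}
with $C$ independent of $p$. The exponent $1-\frac m{n-1}$ is smaller than
$1-\frac mn=\frac kn$. So Theorem~\ref{thm:LMN}(c) and
Proposition~\ref{prop:transfer}(a) give
\[
 \limsup_{p\to\infty}p^{-k/n}\omega_p(M)\le
 \bigl((1+\eps)^m+\eps\bigr)\,a\,\bigl((1+\eps)^{n+1}\Vol(M)\bigr)^{m/n}.
\]
Now let $\eps\to0$.

\emph{Step 2.} We prove the upper bound if $\partial M\ne\emptyset$. Extend the
metric smoothly to the double $M'$ of $M$. Multiply it by a positive function that
equals one on $M$, is at most one everywhere, and is small outside a thin
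neighborhood of $M$. In this way $M$ becomes a domain in a closed manifold $M'$
with $\Vol(M')\le\Vol(M)+\eps$. By Theorem~\ref{thm:LMN}(b),
$\omega_p(M)\le\omega_p(M')$. Apply Step~1 to $M'$ and let $\eps\to0$.

\emph{Step 3.} We prove the lower bound. By the Vitali covering theorem, the
interior of $M$ contains finitely many disjoint closed geodesic balls $\Omega_i$ of
total volume at least $(1-\eps)\Vol(M)$, on which normal coordinates are
$(1+\eps)$-bi-Lipschitz. Let $v_i$ be the volumes of the corresponding Euclidean
balls, $v=\sum_iv_i$, and $p_i=\lfloor pv_i/v\rfloor$. A $(1+\eps)$-bi-Lipschitz
diffeomorphism changes the widths by a factor at most $(1+\eps)^m$. By
Theorem~\ref{thm:LMN}(b) and (c),
\[
 \liminf_{p\to\infty}p^{-k/n}\omega_p(M)\ge
 (1+\eps)^{-m}\,a\sum_i\Bigl(\frac{v_i}v\Bigr)^{k/n}v_i^{m/n}
 =(1+\eps)^{-m}\,a\,v^{m/n}.
\]
Since $v\to\Vol(M)$ as $\eps\to0$, the theorem follows.
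\end{proof}

\begin{remark}
The order of the choices matters. The constant $\Lambda$ grows as the triangulation
is refined, and the constant $C$ in \eqref{eq:upper} grows with $\Lambda$. This does
no harm, because the walls have dimension $n-1$ and the last term of
\eqref{eq:upper} has lower order in $p$. The proof gives no rate of convergence and
does not determine $a(n,m)$.
\end{remark}

\section{Fillings of families}\label{sec:fill}

It remains to prove Theorem~B and Corollary~C. We apply Theorem~D repeatedly with
$W=M$. Each application halves the mass, up to an additive error, and we restore
the boundary by adding its track. The iteration is possible because Theorem~D
returns a family with a majorant.

\begin{proof}[Proof of Theorem~B]
Put $F_x=\partial H_x$. We construct families $H^i$ with $\partial H^i=F$ and
majorants $V^i$, starting from $H^0=H$ and $V^0_x=\vv(H_x)$. Given $H^i$ and $V^i$,
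apply Theorem~D with $W=M$, $s=n$ and $\eps=\frac12$. With the resulting maps put
\[
 H^{i,t}_x=(\phi_{x,t})_\#H^i_x+(\phi_x)_\#\bigl([0,t]\times F_x\bigr)\qquad(0\le t\le1),
\]
and $H^{i+1}=H^{i,1}$. By Lemma~\ref{lem:major}(c), $H_x^{i,t}$ is continuous in
$(x,t)$. We have $H^{i,0}=H^i$ and
\[
 \partial H^{i,t}_x=(\phi_{x,t})_\#F_x+(\phi_{x,t})_\#F_x+F_x=F_x .
\]
So $H^{i+1}$ is homotopic to $H^i$ with the boundary fixed.

The family $[0,1]\times F_x$ in $[0,1]\times M$ is continuous in mass. By
Lemma~\ref{lem:major}, the second term of $H^{i+1}_x$ has the majorant
$(\phi_x)_\#\vv([0,1]\times F_x)$. By Theorem~D(a), the Jacobian of $\phi_x$ on
$[0,1]\times F_x$ is at most
$|\partial_t\phi_{x,t}|\,|d\phi_{x,t}|^{m-1}\le C^mD^{-1/n}$. Let $V^{i+1}$ be the
sum of this majorant and the one of Theorem~D(b). It is a majorant of $H^{i+1}$,
and
\[
 \M(V^{i+1}_x)\le\tfrac12\M(V^i_x)+C_1\Phi(x),\qquad
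 \Phi(x)=D^{-1/n}\M(F_x)+D^{1-m/n},
\]
with $C_1$ depending only on $M$. Hence
$\M(V^i_x)\le2^{-i}\M(H_x)+2C_1\Phi(x)$. The function $\M(H_x)$ is bounded on $X$,
and $\Phi\ge1$. For large $i$ we obtain $\M(H^i_x)\le(2C_1+1)\Phi(x)$ for all $x$.
The family $H'=H^i$ has no concentration of mass, by Lemma~\ref{lem:major}(b).
\end{proof}

\begin{proof}[Proof of Corollary~C]
Let $H^0_x$ be the cone over $F_x$ with vertex $0$. Then $\partial H^0_x=F_x$, as
$F_x$ is a cycle of positive dimension. Taking cones is additive and multiplies
masses by at most $\sqrt n$, so $H^0$ is continuous in mass. Regard $[0,1]^n$ as a
subset of the flat torus $\R^n/2\Z^n$, and let $H'$ be the family given by
Theorem~B for $H^0$. The reflections in the faces of the cube define a
$1$-Lipschitz retraction $f$ of the torus onto $[0,1]^n$. The family
$H_x=f_\#H'_x$ has the required boundary and mass.
\end{proof}

\end{document}
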